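\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm, amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{Petrie's conjecture in the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Petrie conjectured that a homotopy complex projective space with a nontrivial smooth circle action has the standard Pontrjagin classes. We prove this whenever every component of the fixed point set has dimension at least $200$. The bound is independent of the dimension of the manifold, and nothing is assumed about the number of components or the weights. Moreover, we determine the equivariant Pontrjagin classes of such an action. In even complex dimension they are those of a linear action.
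\end{abstract}

\maketitle

\section{Introduction}

Pontrjagin classes are not homotopy invariants. For each $n\ge 3$, surgery produces closed smooth manifolds homotopy equivalent to $\C P^n$ with infinitely many different total Pontrjagin classes. It is expected that a single circle of symmetries restores the invariance. We call a closed smooth $2n$-manifold $X$ with $H^*(X;\Z)=\Z[x]/(x^{n+1})$, $\deg x=2$, a \emph{cohomology $\C P^n$}. The following conjecture was posed in 1972 for manifolds homotopy equivalent to $\C P^n$ (\cite{petr72}).

\medskip
\noindent
{\bf Petrie's conjecture.} If a cohomology $\C P^n$ admits a nontrivial smooth $S^1$-action, then its total Pontrjagin class is $(1+x^2)^{n+1}$.

\medskip

This conjecture motivated the question whether cohomology ring isomorphisms between toric manifolds preserve Pontrjagin classes. Choi, Masuda and Murai \cite{ch-ma-mu15} proved that they do for Bott manifolds, and Choi, Hwang and Jang \cite{ch-hw-ja} then realized those isomorphisms by diffeomorphisms. The conjecture itself is still open.

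It is known to hold for $n\le 4$ (\cite{dejt76}, \cite{jame85}). It also holds in the presence of more structure. Petrie \cite{petr73} proved it for effective actions of an $n$-dimensional torus, and Dessai and Wilking \cite{de-wi04} for tori of dimension greater than $(n+1)/4$. Hattori \cite{hatt78} proved it for actions preserving a stable almost complex structure with the standard first Chern class; see \cite{dess02} for ${\rm Pin}(2)$-actions. For a circle action with no further structure, the classical results treat fixed point sets with two components (\cite{wang75}, \cite{yosh76}), three components (\cite{ts-wa79}) and four components (\cite{masu81}).

Our first theorem allows any number of components.

\begin{theo} \label{theo:1}
Let $X$ be a cohomology $\C P^n$ with a nontrivial smooth $S^1$-action. If every component of the fixed point set has dimension at least $200$, then $p(X)=(1+x^2)^{n+1}$.
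\end{theo}

Thus the conjecture has a stable range which does not depend on $n$. The fixed point set in Theorem~\ref{theo:1} may have as many as $(n+1)/101$ components, whereas an arbitrary action has at most $n+1$. Its dimension may stay bounded as $n$ grows, and the isotropy groups are arbitrary. We do not settle the whole conjecture, since actions with a fixed component of small dimension are not covered.

Our second theorem is an equivariant refinement. Let $F_1,\dots,F_r$ be the fixed components and put $\dim F_i=2(m_i-1)$. Write $H^*(BS^1;\Z)=\Z[t]$ and lift $x$ to $H^2_{S^1}(X;\Z)$. The lift, again denoted by $x$, restricts to $a_it$ at a point of $F_i$ for some integer $a_i$. The \emph{linear model} of $X$ is the projective space of the representation in which the weight $a_i$ has multiplicity $m_i$.

\begin{theo} \label{theo:2}
Under the assumption of Theorem~\ref{theo:1}, there are integers $\rho_w$ $(w\ge1)$, almost all zero, such that the equivariant total Pontrjagin class of $X$ is
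\[
\prod_{i=1}^r\big(1+(x-a_it)^2\big)^{m_i}\prod_{w\ge 1}(1+w^2t^2)^{\rho_w}.
\]
In particular, the tangential representations of $X$ and of its linear model differ by the same virtual representation at every fixed component. If $n$ is even, then $\rho_w=0$ for all $w$.
\end{theo}

A constant difference of this kind is what occurs in Petrie's exotic actions on $\C P^3$ (\cite{petr72b}).

The proof is an induction over the fixed sets of the subgroups $\Z/2^k$. Each step passes from two disjoint submanifolds to the one containing them. Along one of the two, we show that the Chern character of the normal bundle looks like that of a combination of line bundles. The line bundles are then identified from the Euler class by a positivity argument. This shows that fixed components whose integers $a_i$ are far apart are joined by large isotropy submanifolds, and those determine the tangent bundle at all the other components.

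Section~\ref{sect:2} collects what the localization formula says about isotropy submanifolds. Section~\ref{sect:3} contains the algebraic lemmas, and Section~\ref{sect:4} derives from them two splitting results for equivariant vector bundles. The induction is carried out in Section~\ref{sect:5}, and Theorem~\ref{theo:2} is deduced in Section~\ref{sect:6}. Section~\ref{sect:7} discusses the limits of the method.

\section{Equivariant cohomology of isotropy manifolds} \label{sect:2}

Throughout, $X$ is a cohomology $\C P^n$ with a nontrivial smooth $S^1$-action. We use the following standard facts (\cite[Chapter VII, \S5]{bred72}, \cite{petr72}). Each $F_i$ is a cohomology $\C P^{m_i-1}$ whose cohomology is generated by the restriction of $x$, the integers $a_i$ are distinct, and $\sum m_i=n+1$. Putting
\[
y_i=x-a_it,
\]
we have $H^*_{S^1}(F_i;\Z)=\Z[x,t]/(y_i^{m_i})$, and $H^*_{S^1}(X;\Z)$ injects into the direct sum of these rings. For $I\subset\{1,\dots,r\}$ we write $m(I)=\sum_{i\in I}m_i$.

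The total Chern class of a complex vector bundle of rank $k$ over $F_i$ is represented by a unique polynomial in $\Z[y_i]$ of degree less than $m_i$. We factor this polynomial as $(1+\lambda_1y_i)\cdots(1+\lambda_ky_i)$ and call the algebraic integers $\lambda_1,\dots,\lambda_k$ the \emph{Chern roots} of the bundle. Some of them may be zero. An equivariant complex vector bundle $\xi$ decomposes over $F_i$ into weight summands $\xi_{i,w}$ $(w\in\Z)$, and its equivariant Chern character satisfies
\[
\ch\xi|_{F_i}=\sum_w \ch(\xi_{i,w})e^{wt},\qquad \ch(\xi_{i,w})=\sum_\lambda e^{\lambda y_i},
\]
where $\lambda$ runs over the Chern roots of $\xi_{i,w}$. A weight $w$ is \emph{essential} if $\ch(\xi_{i,w})$ is not constant, that is, if some Chern root is nonzero. We put $\nu_{i,w}=(TX\otimes\C)_{i,w}$, so that the normal bundle of $F_i$ is $\bigoplus_{w>0}\nu_{i,w}$.

For $d\ge1$, let $Z_d(i)$ be the component of $X^{\Z/d}$ containing $F_i$. We call such a component $Z$ an \emph{isotropy manifold} and put $I(Z)=\{j\mid F_j\subset Z\}$. Restricting $x$ to $\Z/d$-equivariant cohomology shows that the $a_j$ with $j\in I(Z)$ are congruent modulo $d$.

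Every isotropy manifold is orientable. Indeed, if $d$ is a power of $2$, then the sum of the mod $2$ Betti numbers of $X^{\Z/d}$ is at most $n+1$ by Smith theory, while $\chi(X^{\Z/d})=\chi(X^{S^1})=n+1$. Hence $H^1(X^{\Z/d};\Z/2)=0$. The general case follows because the fixed set of a cyclic group of odd order has a complex normal bundle.

Let $Z$ be an isotropy manifold in $X^{\Z/d}$ and $I=I(Z)$. For $i\in I$, let $2k_i(Z)$ be the codimension of $F_i$ in $Z$, and put
\[
e_i=\prod_{w>0,\ d\mid w}\ \prod_{\lambda}(wt+\lambda y_i),\qquad g_i=\prod_{j\in I\setminus\{i\}}y_j^{m_j},
\]
where $\lambda$ runs over the Chern roots of $\nu_{i,w}$. The polynomial $e_i\in\Z[x,t]$ has degree $k_i(Z)$ and represents the equivariant Euler class of $F_i$ in $Z$. The \emph{defect} of $Z$ is
\begin{equation} \label{eq:defect}
c(Z)=m(I)-1-\tfrac12\dim Z=m(I\setminus\{i\})-k_i(Z).
\end{equation}

The polynomial $E$ below is a cohomological counterpart of the functions $\psi_i$ in \cite{petr72}.

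\begin{lemm} \label{lemm:E}
We have $c(Z)\ge0$, and there is a homogeneous polynomial $E=E_Z\in\Q[x,t]$ of degree $c(Z)$ with the following properties.
\begin{enumerate}
\item $Ee_i\equiv\pm g_i \pmod{y_i^{m_i}}$ for all $i\in I$. In particular, no $y_i$ with $i\in I$ divides $E$.
\item For each $u\in H^*_{S^1}(Z;\Q)$, there is a polynomial in $\Q[x,t]$ which is congruent to $E\cdot u|_{F_i}$ modulo $y_i^{m_i}$ for all $i\in I$.
\end{enumerate}
\end{lemm}

\begin{proof}
The polynomial $g=\prod_{i\in I}y_i^{m_i}$ is monic in $x$, so
\[
\langle h,f\rangle=\sum_{i\in I}\Res_{x=a_it}\frac{hf}{g}\,dx
\]
is a perfect $\Q[t]$-valued pairing on $\Q[x,t]/(g)$. For $f\in\Q[x,t]$, the localization formula (\cite{at-bo84}) gives
\[
\int_Z uf=\sum_{i\in I}\pm\Res_{x=a_it}\frac{u|_{F_i}\,f}{e_i\,y_i^{m_i}}\,dx .
\]
This lies in $\Q[t]$ and vanishes when $g$ divides $f$. Therefore it equals $\langle E_u,f\rangle$ for some polynomial $E_u$. Taking $f=g_iy_i^k$ for all $k\ge0$, we obtain $E_ue_i\equiv\pm u|_{F_i}\,g_i \pmod{y_i^{m_i}}$, with a sign independent of $u$. Let $E$ be the polynomial belonging to $u=1$, which may be taken homogeneous. It satisfies (1), so it is nonzero of degree $c(Z)$. Since $e_i$ is not a zero divisor modulo $y_i^{m_i}$, the polynomial $E_u$ satisfies (2).
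\end{proof}

\begin{coro} \label{coro:E}
\begin{enumerate}
\item If $w>0$ and $\nu_{i,w}\ne0$, then $Z_w(i)$ contains some $F_j$ with $j\neq i$. In particular, $w$ divides $a_i-a_j$.
\item If $m_i>m(I\setminus\{i\})$, then $c(Z)=0$ and $e_i$ is a constant multiple of $g_i$.
\end{enumerate}
\end{coro}

\begin{proof}
Statement (1) follows from $c(Z_w(i))\ge0$. In (2), the polynomials $Ee_i$ and $g_i$ have degree less than $m_i$, so $Ee_i=\pm g_i$. No $y_j$ with $j\in I$ divides $E$, so $E$ is constant.
\end{proof}

The next lemma is classical (\cite{bred72}, \cite{petr72}). We include the short proof.

\begin{lemm} \label{lemm:smith}
If $q$ is a power of a prime, then $Z_q(i)$ has defect zero and contains every $F_j$ with $a_j\equiv a_i\pmod q$.
\end{lemm}

\begin{proof}
We have $c(X)=0$ and $E_X=\int_Xx^n=\pm1$. Putting $y_i=0$ in Lemma~\ref{lemm:E} (1), we get
\[
\prod_{w>0}w^{\rank\nu_{i,w}}=\prod_{j\ne i}|a_i-a_j|^{m_j}.
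\]
By \eqref{eq:defect}, $k_i(Z_q(i))$ is at most the sum of the $m_j$ with $j\ne i$ and $a_j\equiv a_i\pmod q$. Add these inequalities for $q=p,p^2,\dots$, where $p$ is a prime. The two sums are the $p$-adic valuations of the two products above. Hence each inequality is an equality, and the lemma follows.
\end{proof}

\begin{lemm} \label{lemm:two}
Let $w>0$ be an essential weight of $TX\otimes\C$ at $F_i$. If $I(Z_w(i))=\{i,j\}$ and $m_i,m_j\ge3$, then $|a_i-a_j|$ is $w$ or $2w$.
\end{lemm}

\begin{proof}
Put $Z=Z_w(i)$ and $d=a_i-a_j$, so that $y_j=y_i+dt$. By Corollary~\ref{coro:E} (1), every positive weight $w'$ of $Z$ at $F_i$ or $F_j$ divides $d$.

Suppose $m_i\ne m_j$. At the larger of the two components, Corollary~\ref{coro:E} (2) shows that the Chern roots belonging to a weight $w'$ are $\pm w'/d$. They are algebraic integers, so $w'=|d|$. Thus $\Z/|d|$ acts trivially on $Z$, and $w=|d|$.

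Suppose $m_i=m_j=m$. By Lemma~\ref{lemm:E} there are $\alpha,\beta\in\Q$ with
\[
Ee_i=\pm(y_j^m-\alpha y_i^m),\qquad Ee_j=\pm(y_i^m-\beta y_j^m).
\]
Evaluating at the zeros of $e_i$ gives
\begin{equation} \label{eq:alpha}
\alpha=(1-\lambda d/w')^m
\end{equation}
for every positive weight $w'$ of $Z$ at $F_i$ and every Chern root $\lambda$ of $\nu_{i,w'}$. Hence $\alpha$ is an integer, and so is $\beta$ by symmetry.

If $c(Z)>0$, then evaluating at a nontrivial zero of $E$ gives $\alpha\beta=1$, so $\alpha=\pm1$. The same conclusion holds if $Z$ has a positive weight $w'\ne w$ at $F_i$, because $Z_{w'}(i)$ then has positive defect and has the same $\alpha$ by \eqref{eq:alpha}. The product of the nonzero Chern roots of $\nu_{i,w}$ is a nonzero integer, so one of them satisfies $|\lambda|\ge1$. In both cases \eqref{eq:alpha} now gives $|d|/w\le2$.

In the remaining case, $E$ is constant and $w$ is the only positive weight. Then the total Chern class of $\nu_{i,w}$ is $(1+wy_i/d)^m$. Its coefficient $m(w/d)^{m-1}$ of $y_i^{m-1}$ is an integer and $2^{m-1}>m$, so $w=|d|$.
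\end{proof}

\section{Exponential sums} \label{sect:3}

A \emph{line} is a linear form $\ell=\lambda x+ut$ with $\lambda,u\in\Z$. We call $\lambda$ its \emph{slope} and $\ell(a)=\lambda a+u$ its \emph{value} at $a$, so that $\ell=\lambda y_i+\ell(a_i)t$. The line is \emph{flat} if $\lambda=0$. Otherwise its \emph{root} is $-u/\lambda$.

An \emph{exponential sum} is a finite sum $\Theta=\sum\alpha_\ell e^\ell$ with $\alpha_\ell\in\Q$. Its lines are those with $\alpha_\ell\ne0$, and it is \emph{symmetric} if $\alpha_{-\ell}=\alpha_\ell$. We shall often use the following consequence of the Vandermonde determinant: a nonzero linear combination of $K$ exponential functions in one variable vanishes at the origin to order less than $K$.

The first two lemmas are purely algebraic. Fix a set $I$ of indices, positive integers $n_i$ $(i\in I)$, and a homogeneous polynomial $E\in\Q[x,t]$ of degree $c$ which is not divisible by any $y_i$ with $i\in I$. Consider a family $V=(V_i)_{i\in I}$ of finite sums
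\[
V_i=\sum_{w\in\Z}f_{i,w}(y_i)e^{wt},\qquad f_{i,w}\in\Q[y_i]/(y_i^{n_i}).
\]
The \emph{weights} of $V_i$ are the $w$ with $f_{i,w}\ne0$. We say that $V$ is \emph{$E$-regular} if there is $\Phi\in\Q[[x,t]]$ with $\Phi\equiv EV_i\pmod{y_i^{n_i}}$ for all $i\in I$. Every exponential sum defines an $E$-regular family. By Lemma~\ref{lemm:E} (2), the Chern character of an equivariant bundle over $Z$ defines an $E_Z$-regular family with $n_i=m_i$.

\begin{lemm} \label{lemm:vanish}
Let $V$ be $E$-regular, and suppose that $V_i$ has at most $K$ weights. For each $j\ne i$, let $V_j$ be divisible by $y_j^{l_j}$, where $l_j\le n_j$. If $\sum_{j\ne i}l_j\ge c+K$, then $V_i=0$.
\end{lemm}

\begin{proof}
Otherwise $V_i\equiv y_i^l\varphi(t)\pmod{y_i^{l+1}}$, where $l<n_i$ and $\varphi$ is a nonzero combination of at most $K$ exponential functions. The series $\Phi$ is divisible by $y_i^l\prod_{j\neq i}y_j^{l_j}$. Dividing by $y_i^l$ and putting $y_i=0$, we see that $t^c\varphi(t)$ is divisible by $t^{c+K}$. This is impossible.
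\end{proof}

\begin{lemm} \label{lemm:lines}
Let $I=\{i,j\}$ and let $V$ be $E$-regular. Suppose that $V_i$ and $V_j$ have at most $K\ge1$ weights each, and that all these weights are congruent modulo $a_j-a_i$. If $n_i,n_j\ge 2c+2K$, then $V$ is defined by an exponential sum such that, for each of its lines $\ell$, the values $\ell(a_i)$ and $\ell(a_j)$ are weights of $V_i$ and $V_j$ respectively.
\end{lemm}

\begin{proof}
Represent the $f_{i,w}$ and $f_{j,w}$ by polynomials, so that $V_i$ and $V_j$ become power series. Then $E(V_i-V_j)$ lies in the ideal $(y_i^{n_i},y_j^{n_j})$. Hence $V_i-V_j$ has no terms of total degree less than $c+2K$.

Put $d=a_j-a_i$ and $\partial=\partial_t+a_j\partial_x$. Then $\partial y_j=0$ and $\partial y_i=d$. Let $w'$ run over the weights of $V_j$, and let $K'\le K$ be their number. The operator $\prod_{w'}(\partial-w')$ annihilates $V_j$. It sends $V_i$ to $\sum_w(L_wf_{i,w})e^{wt}$, where
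\[
L_w=\prod_{w'}\big(d\,\partial_{y_i}+w-w'\big).
\]
This series therefore has no terms of total degree less than $c+2K-K'$. For $l\le c+K-K'$, its coefficient of $y_i^l$ is a combination of at most $K$ exponential functions of $t$ which vanishes to order $K$, so it is zero. Thus $L_wf_{i,w}$ is divisible by $y_i^{c+K-K'+1}$.

It follows that $f_{i,w}$ agrees modulo $y_i^{c+K}$ with the solution of $L_wf=0$ having the same first $K'$ coefficients. That solution has the form $\sum_{w'}\alpha_{w,w'}e^{(w'-w)y_i/d}$. Put
\[
\Theta=\sum_{w,w'}\alpha_{w,w'}\exp\Big(wt+\frac{w'-w}{d}\,y_i\Big).
\]
The exponent is a line with values $w$ at $a_i$ and $w'$ at $a_j$. The family $V-\Theta$ is $E$-regular, each of its two members has at most $K$ weights, and its $i$-th member is divisible by $y_i^{c+K}$. By Lemma~\ref{lemm:vanish} its $j$-th member vanishes. A second application shows that its $i$-th member vanishes too.
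\end{proof}

The coefficients obtained in this way may be negative. The next lemma shows that a negative coefficient requires a bundle of large rank.

\begin{lemm} \label{lemm:rank}
Let $\zeta$ be a complex vector bundle over $F_i$ with
\[
\ch\zeta=A+By_i+\sum_{l=1}^s\alpha_le^{\lambda_ly_i},
\]
where $A,B$ are constants and the $\lambda_l$ are distinct and nonzero. Then either $\rank\zeta\ge m_i-s-1$, or each $\alpha_l$ is the multiplicity of $\lambda_l$ among the Chern roots of $\zeta$.
\end{lemm}

\begin{proof}
For $2\le k\le m_i-1$, the $k$-th power sum of the Chern roots is $\sum_l\alpha_l\lambda_l^k$. If $\rank\zeta+s\le m_i-2$, the second alternative follows from the Vandermonde determinant.
\end{proof}

\emph{From now on we assume that $m_i\ge101$ for all $i$}, which is the hypothesis of Theorem~\ref{theo:1}.

Let $\xi$ be an equivariant complex vector bundle over an isotropy manifold $Y$, and let $J\subset I(Y)$. We say that an exponential sum $\Theta$ \emph{splits $\xi$ over $J$} if there are rational numbers $\beta_w$, almost all zero and independent of $i$, such that
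\[
\ch\xi|_{F_i}-\Theta-y_i\sum_w\beta_we^{wt}
\]
is congruent modulo $y_i^{m_i}$ to a function of $t$ alone, for each $i\in J$. This function may depend on $i$. For $b\in\Q$ we put
\[
\mu_\Theta(b)=\frac12\sum_{\ell\text{ has root }b}\alpha_\ell,\qquad
m_Y(b)=\begin{cases}m_j&\text{if $b=a_j$ with $j\in I(Y)$,}\\ 0&\text{otherwise.}\end{cases}
\]

\begin{lemm} \label{lemm:euler}
Let $Y$ have defect zero, and let a symmetric exponential sum $\Theta$ split $TY\otimes\C$ over $J$. Suppose that
\begin{enumerate}
\item $m(J)\ge m(I(Y))/6$,
\item $\mu_\Theta(a_i)=m_i$ for all $i\in J$,
\item for some $h\in J$, at most six lines of $\Theta$ take any given value at $a_h$.
\end{enumerate}
Then $\mu_\Theta=m_Y$.
\end{lemm}

\begin{proof}
Put $t=1$ and let $i\in J$. The logarithmic derivative of $e_i$ is $\sum_{w>0}\sum_\lambda\lambda/(w+\lambda y_i)$. Modulo $y_i^{m_i-1}$, it depends only on the power sums of degree $1,\dots,m_i-1$ of the Chern roots of the weight summands. These can be read off from $\Theta$ and the $\beta_w$. Since $\Theta$ is symmetric, we obtain
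\[
\frac{e_i'}{e_i}\equiv\kappa+\sum_{b\ne a_i}\frac{\mu_\Theta(b)}{x-b}\pmod{y_i^{m_i-1}},\qquad \kappa=\sum_{w>0}\frac{\beta_w}{w}.
\]
On the other hand $E_Y$ is constant, so $e_i'/e_i\equiv g_i'/g_i$. Put $\varepsilon=\mu_\Theta-m_Y$. In view of (2), the rational function
\[
\varphi(x)=\kappa+\sum_b\frac{\varepsilon(b)}{x-b}
\]
vanishes to order at least $m_i-1$ at $a_i$ for every $i\in J$.

Put $N=m(I(Y))$ and $S=\{b\mid\varepsilon(b)<0\}$. At most $N/101$ elements of $S$ have the form $a_j$ with $j\in I(Y)$. Any other element is the root of a line with a negative coefficient and with a positive value $w$ at $a_h$. By (3) and Lemma~\ref{lemm:rank}, the summand of weight $w$ at $F_h$ then has rank at least $94$. There are at most $N/94$ such $w$. Hence
\[
2|S|\le 2\Big(\frac{N}{101}+\frac{6N}{94}\Big)<\frac{99}{101}\cdot\frac N6\le\sum_{i\in J}(m_i-2).
\]

Let $G=\prod_{i\in J}(x-a_i)^{2\lfloor (m_i-1)/2\rfloor}$. Its degree is even and greater than $2|S|$. If $f$ is a polynomial of degree at most $2|S|$, then $f\varphi/G$ is $O(x^{-2})$ at infinity and has no pole at the $a_i$ with $i\in J$. The sum of its residues is zero, that is,
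\[
\sum_{\varepsilon(b)\neq0}\varepsilon(b)\frac{f(b)}{G(b)}=0 .
\]
Here $G(b)>0$. Taking $f=\prod_{b\in S}(x-b)^2$ shows that $\varepsilon$ takes no positive value. Taking $f=1$ then shows that $\varepsilon=0$.
\end{proof}

\section{Splitting of vector bundles} \label{sect:4}

For an isotropy manifold $Y$ we put
\[
\Lambda_Y=\sum_{j\in I(Y)}m_j(e^{y_j}+e^{-y_j}).
\]
We call $Y$ \emph{standard} if there is an exponential sum $\rho(t)$ with only flat lines such that
\[
\ch(TY\otimes\C)|_{F_i}=\Lambda_Y+\rho(t)\quad\text{for all $i\in I(Y)$.}
\]
If $Y$ is a standard component of $X^{\Z/q}$ and $w$ is a multiple of $q$, then
\begin{equation} \label{eq:std}
\ch\nu_{i,w}=\text{constant}+m_Y(a_i-w)e^{y_i}+m_Y(a_i+w)e^{-y_i}.
\end{equation}
By Lemma~\ref{lemm:rank} this implies
\begin{equation} \label{eq:stdrank}
\rank\nu_{i,|a_i-a_j|}\ge\min(m_i-3,\ m_j)\quad\text{for distinct $i,j\in I(Y)$.}
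\end{equation}

For a set $I$ of indices, let $\diam I$ be the largest of the differences $a_i-a_j$ with $i,j\in I$. Suppose $|I|\ge2$. The \emph{ends} of $I$ are the two indices at which $a_i$ is smallest and largest. For $i\in I$ put
\[
d_i=\max_{j\in I}|a_i-a_j|,\qquad C_i=\{j\in I\mid a_j\equiv a_i \!\!\pmod{d_i}\}.
\]
Then $d_i\ge\frac12\diam I$. The set $C_i$ consists of $i$ and one end different from $i$, unless $a_i$ lies halfway between the ends. In that case it consists of $i$ and both ends.

\begin{lemm} \label{lemm:long}
Let $Y$ be standard with $|I(Y)|\ge2$, let $i\in I(Y)$, and put $Z=Z_{d_i}(i)$. Then $I(Z)=C_i$, $k_i(Z)\ge98$, and $E_Z$ does not involve $x$. If $i$ is an end, then $c(Z)\le3$.
\end{lemm}

\begin{proof}
By \eqref{eq:stdrank}, $\rank\nu_{h,d_i}\ge98$ for every $h\in C_i$. So each $Z_{d_i}(h)$ contains at least two of the fixed components indexed by $C_i$. Since $|C_i|\le3$, we get $I(Z)=C_i$.

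Put $t=1$. By \eqref{eq:std}, the Euler class $e_h$ of $F_h$ in $Z$ is congruent to a nonzero constant multiple of $g_h$ modulo $y_h^{m_h}$. Hence $E_Z$ is constant modulo $y_h^{m_h}$ for each $h\in C_i$. Therefore $\partial_xE_Z$ is divisible by a polynomial of degree at least $m(C_i)-3>c(Z)$, and it vanishes.

For the last statement, apply \eqref{eq:defect} and \eqref{eq:stdrank} at an end $h$ for which $m_h$ is the larger of the two.
\end{proof}

The first splitting result allows any rank but restricts the essential weights.

\begin{prop} \label{prop:window}
Let $Y$ be standard with $\delta=\diam I(Y)>0$, and let $\xi$ be the complexification of a real equivariant bundle over $Y$. Suppose that the essential weights of $\xi$ at each $F_i$ lie in
\[
\Omega_i=(-\delta,\delta)\cup T_i\cup(-T_i),
\]
where $T_i$ is a closed interval of length $\delta$. Then $\xi$ is split over $I(Y)$ by a symmetric exponential sum $\Theta$ with the following properties.
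\begin{enumerate}
\item If $h$ is an end, then the values at $a_h$ of the lines of $\Theta$ are weights of $\xi$ at $F_h$, and each value is taken by at most six lines.
\item The slopes of the lines of $\Theta$ lie in a set $\Sigma$ of at most $33$ integers which contains $0$ and $\pm1$.
\end{enumerate}
\end{prop}

\begin{proof}
A residue class modulo $\delta$ meets $\Omega_i$ in at most $6$ points. A residue class modulo $d\ge\delta/2$ meets it in at most $10$ points.

Consider the family $U_i=\partial_x(\ch\xi|_{F_i})$, with $n_i=m_i-1$. The weights of $U_i$ are the essential weights of $\xi$ at $F_i$. Over $Z=Z_{d_i}(i)$, the bundle $\xi$ is the sum of its isotypic summands for the group $\Z/d_i$. The Chern character of each summand is $E_Z$-regular. So is its derivative, because $E_Z$ does not involve $x$. Thus, for each residue class $\sigma$ modulo $d_i$, the part $U^\sigma$ of $U$ with weights in $\sigma$ is an $E_Z$-regular family on $C_i$.

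First let $i$ be an end, so that $d_i=\delta$. Apply Lemma~\ref{lemm:lines} with $c\le3$ and $K=6$ to each $U^\sigma$, and add the results. We obtain an exponential sum $\Theta'$ which equals $U$ at both ends. The two values of any of its lines at the ends are essential weights there, and they are congruent modulo $\delta$. A line is determined by these two values, so $\Theta'$ satisfies (1). If $h,h'$ are the ends, then $\delta^{-1}(\Omega_h-\Omega_{h'})$ is a union of nine intervals whose lengths add up to $24$. The integers in it form a set $\Sigma$ as in (2).

Now let $i$ be any other index. The elements of $C_i\setminus\{i\}$ are ends. Let $\Theta'^\sigma$ be the part of $\Theta'$ whose lines have their value at $a_i$ in $\sigma$. Since slopes are integers, this is equivalent to having the value at $a_j$ in $\sigma$, for any $j\in C_i$. Hence $U^\sigma-\Theta'^\sigma$ vanishes on $C_i\setminus\{i\}$. Counting at an end in $C_i$ shows that $\Theta'^\sigma$ has at most $60$ lines. So $U^\sigma-\Theta'^\sigma$ has at most $70$ weights at $i$. We also have
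\[
\sum_{j\in C_i\setminus\{i\}}n_j-c(Z)\ge k_i(Z)-2\ge96 .
\]
By Lemma~\ref{lemm:vanish}, $U^\sigma_i=\Theta'^\sigma$ for each $\sigma$. Thus $U=\Theta'$ on all of $I(Y)$.

Write $\Theta'=\partial_x\Theta+\sum\beta_we^{wt}$, where $\Theta$ has no flat lines. Then $\Theta$ splits $\xi$ over $I(Y)$. Finally, $\ch\xi$ is invariant under $(x,t)\mapsto(-x,-t)$, so we may replace $\Theta$ by its average under this substitution. The values of the lines at the ends are still essential weights, so (1) and (2) remain true.
\end{proof}

The second splitting result allows any weights but restricts the rank. It is a variant of the classical fact that a plane curve with too many flexes contains a line.

\begin{prop} \label{prop:flex}
Let $Y$ be an isotropy manifold of defect zero, and let $\xi$ be an equivariant complex vector bundle of rank $R$ over $Y$ with $2R\le\sum_{i\in I(Y)}(m_i-2)$. Then there are linear forms $\ell_1,\dots,\ell_R\in\C x+\C t$ such that, for all $i\in I(Y)$,
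\begin{equation} \label{eq:flex}
\prod_{k=1}^R(z-\ell_k)\equiv\prod_w\prod_\lambda(z-wt-\lambda y_i)\pmod{y_i^{m_i}},
\end{equation}
where $\lambda$ runs over the Chern roots of $\xi_{i,w}$. In particular, $\ch\xi|_{F_i}=\sum_ke^{\ell_k}$.
\end{prop}

\begin{proof}
Let $P_i$ be the right hand side of \eqref{eq:flex}. Apply Lemma~\ref{lemm:E} (2) to the equivariant Chern classes of $\xi$. Since $E_Y$ is constant, we obtain a homogeneous polynomial $P(x,t,z)$ of degree $R$, monic in $z$, with $P\equiv P_i\pmod{y_i^{m_i}}$ for all $i$. We must show that $P$ is a product of linear factors.

Put $t=1$. Let $s_k(x)$ be the $k$-th power sum of the roots of $P$ as a polynomial in $z$. Let $Q$ be the part of
\[
P\cdot\sum_{k\ge0}\frac{s_{k+2}''(x)}{(k+1)(k+2)}\,z^{-k-1}
\]
which is polynomial in $z$. Its total degree is at most $R-1$. Define $Q_i$ from $P_i$ in the same way. Then $Q\equiv Q_i\pmod{y_i^{m_i-2}}$, and $Q_i/P_i=\sum_{w,\lambda}\lambda^2/(z-w-\lambda y_i)$. Hence $\partial_x^2\log P_i=\partial_z(Q_i/P_i)$. It follows that the polynomial
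\[
P^2\big(\partial_x^2\log P-\partial_z(Q/P)\big)=PP_{xx}-P_x^2-PQ_z+P_zQ
\]
is divisible by $\prod_iy_i^{m_i-2}$. Its degree is at most $2R-2$, so it is zero.

Thus $\partial_x^2\log P$ has no residues as a function of $z$. Near a general value of $x$, let $z=f(x)$ be a root of $P$ of multiplicity $k$. The residue along it is $-kf''(x)$. Therefore every root is an affine function of $x$.
\end{proof}

\section{Proof of Theorem~\ref{theo:1}} \label{sect:5}

The theorem will follow from the case $Y=X$ of the next proposition.

\begin{prop} \label{prop:main}
Let $q$ be a power of $2$, possibly $1$, and let $Y$ be a component of $X^{\Z/q}$ with $|I(Y)|\ge2$. Then $Y$ is standard.
\end{prop}

We argue by induction on the cardinality of $I=I(Y)$, and put $D=\diam I$. By Corollary~\ref{coro:E} (1), all weights of $TY\otimes\C$ lie in $[-D,D]$.

By Lemma~\ref{lemm:smith}, $Y$ does not change if we take $q$ to be the largest power of $2$ dividing all $a_i-a_j$ with $i,j\in I$. We do so, and call an integer \emph{$q$-odd} if it is congruent to $q$ modulo $2q$. The $a_i$ fall into two classes modulo $2q$, which give a partition $I=I'\sqcup I''$. These are the index sets of two components $Y'$ and $Y''$ of $X^{\Z/2q}$. The manifolds $Y$, $Y'$ and $Y''$ have defect zero. By induction, each of $Y'$ and $Y''$ is standard or is a single fixed component.

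Let $\xi'$ and $\xi''$ be the complexified normal bundles of $Y'$ and $Y''$ in $Y$. They have ranks $2m(I'')$ and $2m(I')$. Their weights are $q$-odd, and so are the differences $a_i-a_j$ with $i\in I'$ and $j\in I''$.

The main step is the following lemma.

\begin{lemm} \label{lemm:live}
Let $i,j\in I$ with $d=|a_i-a_j|\ge D/2$. After exchanging $i$ and $j$ if necessary, we have
\begin{equation} \label{eq:live}
\rank\nu_{i,d}\ge\min(m_i-33,\ m_j).
\end{equation}
\end{lemm}

\begin{proof}
If $i$ and $j$ lie in the same part, this follows from \eqref{eq:stdrank}. So we assume that they lie in different parts.

Suppose first that $I=\{i,j\}$. The positive weights of $Y$ and the number $D$ are all $q$-odd. By Lemma~\ref{lemm:two}, $D$ is the only positive weight which can be essential. Since $E_Y$ is constant, Lemma~\ref{lemm:E} (1) shows that $\nu_{i,D}$ has total Chern class $(1+Dy_i/(a_i-a_j))^{m_j}$. The same applies at $F_j$. Hence
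\begin{equation} \label{eq:base}
\text{if $|I|=2$, then \eqref{eq:std} holds for all nonzero multiples $w$ of $q$,}
\end{equation}
and \eqref{eq:live} follows from Lemma~\ref{lemm:rank}.

Now let $|I|\ge3$, and choose the notation so that $\delta=\diam I'\ge\diam I''$. Then $\delta>0$ and $Y'$ is standard. Let $w\ge\delta$ be an essential weight of $\xi'$ at $F_h$, where $h\in I'$. As $w$ is $q$-odd, we have $w>\delta$. So $I(Z_w(h))$ contains at most one element from each part, and it equals $\{h,k\}$ for some $k\in I''$. Since $a_h-a_k$ is $q$-odd, Lemma~\ref{lemm:two} gives $w=|a_h-a_k|$. The numbers $a_h-a_k$ with $k\in I''$ lie in an interval of length $\delta$. Therefore Proposition~\ref{prop:window} applies to $\xi'$. Let $\Theta$ and $\Sigma$ be the exponential sum and the set of slopes it provides. The lines of $\Theta$ have $q$-odd values at the ends of $I'$, and hence at every $a_h$ with $h\in I'$.

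\smallskip
\emph{Case 1: $m(I')\ge m(I)/6$.} Take $i\in I'$ and $j\in I''$. The sum $\Lambda_{Y'}+\Theta$ splits $TY\otimes\C$ over $I'$. At $a_h$ with $h\in I'$, the values of the lines of $\Lambda_{Y'}$ are multiples of $2q$, each taken at most twice. So the hypotheses of Lemma~\ref{lemm:euler} hold, and $\mu_\Theta(a_j)=m_j$.

A line of $\Theta$ with root $a_j$ has the form $\lambda y_j$. Its value at $a_i$ is $q$-odd, so $\lambda$ is odd. If $|\lambda|\ge3$, this value lies outside $[-D,D]$, and the corresponding weight summand of $\xi'$ is zero. This contradicts Lemma~\ref{lemm:rank}, since there are at most $32$ nonzero slopes. Hence $\lambda=\pm1$, and both $e^{y_j}$ and $e^{-y_j}$ have coefficient $m_j$ in $\Theta$. Lemma~\ref{lemm:rank}, applied to $\nu_{i,d}$ with $s\le32$, gives \eqref{eq:live}.

\smallskip
\emph{Case 2: $m(I')<m(I)/6$.} Take $i\in I''$ and $j\in I'$. Since $m(I'')>5m(I')$, Proposition~\ref{prop:flex} applies to $\xi''$, with $R=2m(I')$. We obtain linear forms $\ell_1,\dots,\ell_R$. As $R<m(I'')$, the left hand side of \eqref{eq:flex} is determined by the congruences. It is therefore even in $z$, and the $\ell_k$ come in pairs of opposite sign.

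At each fixed component, the Euler class of $Y''$ in $Y$ is the quotient of the Euler classes of that component in $Y$ and in $Y''$. By Lemma~\ref{lemm:E} (1) it equals $\pm(E_{Y''}/E_Y)\prod_{h\in I'}y_h^{m_h}$. Putting $z=0$ in \eqref{eq:flex} and using $R<m(I'')$ again, we get
\[
\ell_1\cdots\ell_R=\pm(E_{Y''}/E_Y)^2\prod_{h\in I'}y_h^{2m_h}.
\]
Thus each $\ell_k$ has the form $\lambda_ky_h$ with $\lambda_k\ne0$, and each $h\in I'$ occurs $2m_h$ times. The number $\lambda_k(a_i-a_h)$ is a weight of $\xi''$ at $F_i$. In particular $\lambda_k$ is rational.

We claim that the $\lambda_k$ are integers. If $Y''=F_i$, then \eqref{eq:flex} is an equality because $R<m_i$. The $\lambda_k$ are then Chern roots, and the claim follows. Otherwise $Y''$ is standard. Since $E_Y$ is constant, one power series $\Phi(x,t)$ represents $\ch(TY\otimes\C)$ at all fixed components of $Y$. We compute $\Phi(x,0)$ at a component in $Y''$ and at a component in $Y'$, and find
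\[
\sum_{k=1}^Re^{\lambda_kx}\equiv Bx+\sum_{\lambda\in\Sigma}\gamma_\lambda e^{\lambda x}\pmod{x^{101}}
\]
for some constants $B$ and $\gamma_\lambda$. Apply the operator $\prod_{\lambda\in\Sigma}(\partial_x-\lambda)^2$, which has order at most $66$, and put $x=0$. This gives
\[
\sum_{k=1}^R\prod_{\lambda\in\Sigma}(\lambda_k-\lambda)^2=0.
\]
Hence every $\lambda_k$ lies in $\Sigma$, and the claim is proved.

If $\ell_k=\lambda_ky_j$, then $\lambda_kd$ is $q$-odd and $|\lambda_k|d\le D$, so $\lambda_k=\pm1$. Therefore $y_j$ and $-y_j$ each occur $m_j$ times among the $\ell_k$. If $Y''=F_i$, the equality \eqref{eq:flex} gives $\rank\nu_{i,d}\ge m_j$. Otherwise Lemma~\ref{lemm:rank} with $s\le32$ gives \eqref{eq:live}.
\end{proof}

In the rest of this section, the ends and the symbols $d_i$ and $C_i$ refer to the whole set $I$. We denote the ends by $h$ and $h'$.

\begin{lemm} \label{lemm:joined}
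For every $i\in I$, the manifold $Z=Z_{d_i}(i)$ satisfies $I(Z)=C_i$ and $k_i(Z)\ge35$. If $i$ is an end, then $c(Z)\le33$.
\end{lemm}

\begin{proof}
Suppose $C_i=\{i,j\}$. By Lemma~\ref{lemm:live} and Corollary~\ref{coro:E} (1), we have $I(Z)=C_i$. If $m_i\ne m_j$, then $c(Z)=0$ by Corollary~\ref{coro:E} (2). If $m_i=m_j$, then $c(Z)\le33$ by \eqref{eq:live}. In either case $k_i(Z)=m_j-c(Z)\ge68$. This covers the ends.

Suppose $C_i=\{i,h,h'\}$, so that $d_i=D/2$. Apply Lemma~\ref{lemm:live} to $i$ and $h$. If \eqref{eq:live} holds at $F_i$, then $k_i(Z)\ge68$. Moreover $Z$ contains one of $F_h$ and $F_{h'}$, hence it contains $Z_D(h)$ and both of them.

If \eqref{eq:live} holds at $F_h$, then $Z_D(h)$ has complex codimension at least $68$ in $Z_{D/2}(h)$. Since $c(Z_D(h))\le33$ and defects are non-negative, $Z_{D/2}(h)$ must contain a third fixed component. This component is $F_i$, so $Z_{D/2}(h)=Z$. Comparing dimensions gives $k_i(Z)\ge m_h+m_{h'}-m_i+35$, which suffices when $m_i\le m_h+m_{h'}$. When $m_i>m_h+m_{h'}$, Corollary~\ref{coro:E} (2) gives $k_i(Z)=m_h+m_{h'}$.
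\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Decompose $TY\otimes\C$ over $Z_D(h)$ into its isotypic summands for $\Z/D$. Each summand has at most three weights at each end. By Lemma~\ref{lemm:joined}, we may apply Lemma~\ref{lemm:lines} with $c\le33$ and $K=3$. We obtain an exponential sum $\Psi$ which equals $\ch(TY\otimes\C)$ at both ends, and after averaging we may assume that it is symmetric. The values of its lines at the ends are multiples of $q$ lying in $[-D,D]$.

It follows that at most three lines of $\Psi$ take any given value at $a_h$, and that all slopes have absolute value at most $2$. Slope $\pm2$ is possible only for the lines $\pm2(x-b_0t)$, where $b_0=(a_h+a_{h'})/2$.

Let $i\in I$ be different from the ends. The lines of $\Psi$ have their values at $a_i$ in $[-D,D]$ as well. Over $Z=Z_{d_i}(i)$, decompose $\ch(TY\otimes\C)-\Psi$ according to residue classes modulo $d_i$, as in the proof of Proposition~\ref{prop:window}. Each part is $E_Z$-regular, vanishes on $C_i\setminus\{i\}$, and has at most five weights at $i$. Since $m(C_i\setminus\{i\})-c(Z)=k_i(Z)\ge5$, Lemma~\ref{lemm:vanish} shows that it vanishes at $i$. Thus
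\begin{equation} \label{eq:Psi}
\ch(TY\otimes\C)|_{F_i}=\Psi\quad\text{for all $i\in I$.}
\end{equation}
It remains to show that $\Psi-\Lambda_Y$ has only flat lines. We use that the five functions $e^{\lambda y_i}$ with $|\lambda|\le2$ are linearly independent modulo $y_i^{m_i}$.

If $|I|=2$, then by \eqref{eq:base} a non-flat line of $\Psi-\Lambda_Y$ would have value $0$ at both $a_h$ and $a_{h'}$. This is impossible, so $Y$ is standard.

Let $|I|\ge3$, and let $\alpha_0$ be the coefficient of the zero line in $\Psi$. Comparing the ranks of the parts of weight zero in \eqref{eq:Psi}, we get $2(m_i-1)=\alpha_0+2\mu_\Psi(a_i)$. So $\mu_\Psi(a_i)-m_i$ is independent of $i\in I$. One of $Y'$ and $Y''$ contains at least two fixed components and is standard. At these components, \eqref{eq:std} with $w=0$ gives $\mu_\Psi(a_i)=m_i$. Hence this holds for all $i\in I$, and Lemma~\ref{lemm:euler} with $J=I$ yields $\mu_\Psi=m_Y$.

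The proof will be complete once we show that the line $2(x-b_0t)$ does not occur in $\Psi$. If $D$ is $q$-odd, then $D/2$ is not a multiple of $q$. So $m_Y(b_0)=0$, and $x-b_0t$ is not a line of $\Psi$. The coefficient of $2(x-b_0t)$ is then $\mu_\Psi(b_0)=0$. If $2q$ divides $D$, then $F_h$ and $F_{h'}$ both lie in $Y'$ or both lie in $Y''$, and that manifold is standard. Formula \eqref{eq:std} for $\nu_{h,D}$ then excludes the slopes $\pm2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:1}]
The action is nontrivial, so $r\ge2$, and $X$ is standard by Proposition~\ref{prop:main}. Since restriction to the fixed point set is injective, the equality
\begin{equation} \label{eq:final}
\ch(TX\otimes\C)=\sum_{i=1}^rm_i(e^{y_i}+e^{-y_i})+\sum_{w\in\Z}\rho_we^{wt}
\end{equation}
holds in the completed rational equivariant cohomology of $X$, for suitable constants $\rho_w$. Putting $t=0$, we see that the ordinary Chern character of $TX\otimes\C$ is $(n+1)(e^x+e^{-x})-2$. As $H^*(X;\Z)$ is torsion free, $p(X)=(1+x^2)^{n+1}$.
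\end{proof}

\section{Proof of Theorem~\ref{theo:2}} \label{sect:6}

Restricting \eqref{eq:final} to a point of $F_i$ gives
\[
\rho_w=\rho_{-w}=\rank\nu_{i,w}-m_X(a_i-w)-m_X(a_i+w)\quad\text{for $w\ge1$.}
\]
So $\rho_w$ is an integer. It is the difference between the multiplicities of the weight $w$ in $X$ and in the linear model, for every $i$. The formula for the equivariant Pontrjagin class follows from \eqref{eq:final}, because $H^*_{S^1}(X;\Z)$ is torsion free.

Suppose that $n$ is even, and orient $X$ by $\int_Xx^n=1$. By \eqref{eq:final}, the equivariant $L$-class of $X$ is
\[
\prod_{i=1}^r\Big(\frac{y_i}{\tanh y_i}\Big)^{m_i}\cdot f(t),\qquad f(t)=\prod_{w\ge1}\Big(\frac{wt}{\tanh wt}\Big)^{\rho_w}.
\]
The first factor is also the equivariant $L$-class of the linear model. Since $E_X=1$, a polynomial in $x$ and $t$ has the same integral over $X$ as over the linear model. By the rigidity of the signature (\cite{at-hi70}), the integral of the equivariant $L$-class of a closed oriented $S^1$-manifold is the constant equal to its signature. Both manifolds have signature $1$, so $f(t)=1$.

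If some $\rho_w$ were nonzero, then for the largest such $w$ the function $f$ would have a zero or a pole at $t=\pi\sqrt{-1}/(2w)$. Hence all $\rho_w$ vanish, and the theorem is proved. \qed

\section{Concluding remarks} \label{sect:7}

The induction uses Lemma~\ref{lemm:smith} only for the prime $2$, and information at this prime cannot be dispensed with. The smooth quadric of complex dimension $2m-1$ has the cohomology ring of $\C P^{2m-1}$ over $\Z[1/2]$. It admits a circle action whose fixed point set consists of two copies of $\C P^{m-1}$, and its total Pontrjagin class is $(1+x^2)^{2m+1}/(1+4x^2)$. The denominator corresponds to the line of slope $2$ excluded at the end of the proof of Proposition~\ref{prop:main}.

By Theorem~\ref{theo:1}, a counterexample to Petrie's conjecture in any dimension must have a fixed component of dimension at most $198$. We have not tried to optimize this number. However, better estimates alone will not reach isolated fixed points. Lemma~\ref{lemm:two} uses the integrality of the Chern classes of the weight summands to show that a large weight is one of the differences $a_i-a_j$, and not merely a divisor of one. Over a point there are no Chern classes. To carry the induction of Section~\ref{sect:5} through for all actions, one would first need a substitute for that lemma.

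\end{document}
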